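\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title{Trilinear periods and products of cusp forms for $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $GL_n$ over a number field, with central characters of product one. We prove that for $n\geq 32$ the trilinear period $\int\varphi_1\varphi_2\varphi_3$ never vanishes identically. Equivalently, the closed span of the products of forms from any two cuspidal representations contains every cusp form with the appropriate central character. The period has no known unfolding. We show that it nevertheless converges to an Euler product when Steinberg vectors are inserted at a place of growing norm, and that no local factor of this product is identically zero.
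\end{abstract}

\maketitle

\section{Introduction}

The integrals of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} and of Jacquet and Shalika \cite{JS} pair cusp forms with a mirabolic Eisenstein series. They represent the Rankin--Selberg and the exterior square $L$-functions, and their residues are the bilinear period and the Shalika period. Cogdell and Piatetski-Shapiro \cite{CPS} and Jo \cite{Jo} compute the local $L$-functions from exceptional poles, which detect the local analogues of these periods. For recent work on the local exterior square factors, see \cite{JLST,JY,Ra}. This theory rests on two facts: the integral unfolds to Whittaker functions, and the local invariant functionals are unique.

Both facts are lost for $n\geq3$ if the Eisenstein series in the Rankin--Selberg integral is replaced by a third cusp form. Let $F$ be a number field with ring of adeles $\A$, and let $G=GL_n$ with center $Z$. Let $\pi_1,\pi_2,\pi_3$ be irreducible unitary cuspidal representations of $G(\A)$ whose central characters satisfy $\omega_1\omega_2\omega_3=1$. The \emph{trilinear period} is
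\[
\mathcal P(\varphi_1\otimes\varphi_2\otimes\varphi_3)=\int_{Z(\A)G(F)\backslash G(\A)}\varphi_1(g)\varphi_2(g)\varphi_3(g)\,dg,\qquad \varphi_j\in\pi_j .
\]
It tells us which cusp forms occur in a product of two cusp forms.

For $n=2$ the period is well understood. Prasad \cite{Pr} shows that the local invariant trilinear forms are unique and that their existence is governed by root numbers. Harris and Kudla \cite{HK} and Ichino \cite{Ic} show that, when they exist, $\mathcal P\neq0$ if and only if $L(\frac12,\pi_1\times\pi_2\times\pi_3)\neq0$. For $n\geq3$ the diagonal subgroup of $G^3$ is not spherical, and we know of no earlier criterion for the non-vanishing of $\mathcal P$. In this paper we show that for large $n$ there is no obstruction at all, local or global.

We assume throughout that $n\geq32$. Let $N$ be the upper triangular unipotent subgroup. In Section 2 we fix non-degenerate characters $\psi_1,\psi_2,\psi_3$ of $N$ with product one, and we take the Whittaker model of $\pi_j$ with respect to $\psi_j$. The proof has two parts.

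\vskip.1in
\noindent\textbf{The limit formula}\par
Let $\varphi_j\in\pi_j$ be factorizable, with Whittaker function $W_j$. For almost every place $v$ there is an explicit $\Xi_v\in\pi_1\otimes\pi_2\otimes\pi_3$, which differs from $\varphi_1\otimes\varphi_2\otimes\varphi_3$ only at $v$, such that
\[
\lim_{q_v\to\infty}q_v^{\,n(n^2-1)/6}\,\mathcal P(\Xi_v)=\int_{Z(\A)N(\A)\backslash G(\A)}W_1(g)W_2(g)W_3(g)\,dg .
\]
The right hand side is an absolutely convergent Euler product.

\vskip.1in
\noindent\textbf{The local integrals}\par
Over a local field of characteristic zero, the integral $\int_{ZN\backslash G}W_1W_2W_3$ is a non-zero invariant trilinear form on any three irreducible generic unitary representations whose central characters have product one.

\vskip.1in
Together these give the main result.

\begin{theorem*}
Let $F$ be a number field and $n\geq32$. Let $\pi_1$ and $\pi_2$ be irreducible unitary cuspidal representations of $GL_n(\A)$.
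\begin{enumerate}
\item[$(\mathrm i)$] For every irreducible unitary cuspidal $\pi_3$ with $\omega_1\omega_2\omega_3=1$, the period $\mathcal P$ is non-zero on $\pi_1\otimes\pi_2\otimes\pi_3$.
\item[$(\mathrm{ii})$] The $L^2$-closure of the span of the products $\varphi_1\varphi_2$, with $\varphi_j\in\pi_j$, contains every cusp form with central character $\omega_1\omega_2$.
\end{enumerate}
\end{theorem*}

We have not optimized the number $32$, and the cases $3\leq n\leq31$ are left open. The limit formula involves an Euler product in its range of absolute convergence, so it gives no analytic continuation of triple product $L$-functions. We do not treat the analogous problem for the Jacquet--Shalika integral.

The idea comes from the work of Brumley and Templier \cite{BT}, who found that Whittaker functions make cusp forms on $GL_n$ very large high in the cusp. For our vectors this peak carries a negligible part of the $L^2$-norm but almost all of the $L^3$-norm. It therefore determines the period. Several other tools are borrowed. We use the exchange of roots \cite{JPSS,GRS}, the argument of Stein and Tomas \cite{To}, and Macdonald's formulas \cite{Mac}. The local argument uses Howe vectors and the microlocal point of view of Nelson and Venkatesh \cite{NV}.

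The paper is organized as follows. Section 2 collects known estimates for Whittaker functions. In Section 3 we prove an $\ell^3$ estimate over finite fields, and in Section 4 we bound the Whittaker functions of Steinberg vectors. Section 5 shows that the $L^3$-norm is concentrated at the peak. The limit formula is proved in Section 6. Section 7 treats the local integrals and completes the proof of the Theorem.

\section{Whittaker Models and the Trilinear Integral}

Let $B=TN$ be the upper triangular Borel subgroup, $K$ the standard maximal compact subgroup, and $\alpha_1,\dots,\alpha_{n-1}$ the simple roots. Locally and globally, $\delta=\prod_i|\alpha_i|^{i(n-i)}$ is the modular character of $B$. We extend $|\alpha_i|$ and $\delta$ to $G$ by the Iwasawa decomposition. We use the measure $\delta(a)^{-1}du\,da\,dk$, where $N(F)\backslash N(\A)$, $K_v$ and $T(\mathcal O_v)$ have volume one. Implied constants may depend on $n$, $F$, and the representations and vectors that have been fixed. They never depend on the varying place $v$.

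Let $E_{ij}$ be the matrix units and $\langle X,Y\rangle=\mathrm{Tr}(XY)$. Put
\[
f_j=\sum_{i=1}^{n-1}c_{ji}E_{i+1,i},\qquad c_{1i}=1,\quad c_{2i}=i,\quad c_{3i}=-1-i .
\]
Then $f_1+f_2+f_3=0$. Fix a non-trivial character $\psi$ of $F\backslash\A$ and set $\psi_j(u)=\psi(\langle f_j,u\rangle)$ for $u\in N$.

Put $d_i=\min(i,n-i)$. For a dominant $\lambda\in\mathbb Z^n$ we write
\[
\|\lambda\|=\sum_i d_i(\lambda_i-\lambda_{i+1})=\sum_i|\lambda_i-\lambda_{\lceil n/2\rceil}| .
\]
Sums over $\lambda$ are taken over dominant $\lambda$ with $\lambda_n=0$.

An irreducible generic unitary representation over a local field is induced from tempered representations twisted by characters $|\det|^x$ with $|x|<\frac12$. The standard asymptotics of Whittaker functions (\cite{LM}, \cite[Section 15.2]{Wa}) then give, for every $A>0$,
\begin{equation}\label{gauge}
|W(ak)|\leq\nu_A(W)\,\delta(a)^{1/2}\prod_i|\alpha_i(a)|^{-d_i/2}(1+|\alpha_i(a)|)^{-A}.
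\end{equation}
At an archimedean place $\nu_A$ is a continuous seminorm on the smooth vectors.

Let $t=(t_1,\dots,t_n)$ be the Satake parameter of a unitary cuspidal representation at a place with residue field of order $q$. Luo, Rudnick and Sarnak \cite{LRS} prove that $q^{-\theta}\leq|t_i|\leq q^{\theta}$ with $\theta=\frac12-\frac1{n^2+1}$. Since $\prod|t_i|=1$, we have
\begin{equation}\label{LRS}
|t^\mu|\leq q^{\theta\|\lambda\|}\quad\text{for $\mu$ in the convex hull of the permutations of $\lambda$.}
\end{equation}
There are at most $(1+\|\lambda\|)^{n^2/2}$ Gelfand--Tsetlin patterns with top row $\lambda$. By Shintani's formula, the normalized spherical Whittaker function therefore satisfies
\begin{equation}\label{sph}
\delta(\varpi^\lambda)^{-1}|W(\varpi^\lambda)|^2\leq(1+\|\lambda\|)^{n^2}q^{2\theta\|\lambda\|}.
\end{equation}

\begin{lemma}\label{conv}
Let $W$ be the Whittaker function of a factorizable vector in a unitary cuspidal representation. Let $h_\kappa=\prod_i|\alpha_i|^{\kappa_i}$ with $\kappa_i\geq2d_i$. Then $|W|^2h_\kappa$ and $|W|^3$ are integrable on $Z(\A)N(\A)\backslash G(\A)$.
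\end{lemma}

\begin{proof}
The local integrals converge by \eqref{gauge}. We have $h_\kappa(\varpi^\lambda)\leq q^{-2\|\lambda\|}$ and $\delta(\varpi^\lambda)^{1/2}\leq q^{-8\|\lambda\|}$. By \eqref{sph}, the unramified factors of both integrals are $1+O(q^{2\theta-2})$, and $2\theta-2<-1$.
\end{proof}

It follows that
\[
I(W_1,W_2,W_3)=\int_{Z(\A)N(\A)\backslash G(\A)}W_1(g)W_2(g)W_3(g)\,dg
\]
converges absolutely and is a product of local integrals. The unramified factor is $\sum_\lambda\delta(\varpi^\lambda)^{1/2}\prod_j s_\lambda(t^{(j)})$, where $s_\lambda$ is the Schur polynomial and $t^{(j)}$ is the Satake parameter of $\pi_j$. This factor is $1+O(q^{2\theta-2})$.

\section{Bessel Functions over Finite Fields}

Let $\sG=GL_n(\mathbb F_q)$, with center $\sZ$ and upper unipotent subgroup $\sN$. Fix a non-degenerate character $\chi$ of $\sN$. An irreducible generic representation $\sigma$ has a unit $(\sN,\chi)$-eigenvector $e$, unique up to a scalar. Its Bessel function is $J_\sigma(g)=(\sigma(g)e,e)$.

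By Gelfand \cite{Ge}, $J_\sigma$ is supported on the Bruhat cells of the block anti-diagonal permutations $w$ with identity blocks, of sizes $n_1,\dots,n_b$ say. Such a $w$ has length $\ell(w)=\sum_{i<j}n_in_j$. In its cell the support consists of at most $q^{\ell(w)+b-1}$ cosets of $\sZ\sN$. For $w=1$ it is $\sZ\sN$. Put $r=n-\max n_i$. Then
\begin{equation}\label{length}
b-1\leq r,\qquad \max\{nr/2,\ r(n-r)\}\leq\ell(w)\leq r(n-r)+\tfrac12r(r-1).
\end{equation}

\begin{lemma}\label{bessel}
We have $\sum_{g\in\sG/\sZ\sN}|J_\sigma(g)|^2\ll q^{n-1}$. On the cell of $w$,
\[
|J_\sigma|\ll q^{(n-1-\ell(w))/2}\qquad\text{and}\qquad |J_\sigma|\leq q^{-r(n-r-1)/2}.
\]
\end{lemma}

\begin{proof}
Restriction to the mirabolic subgroup gives $\dim\sigma\geq\prod_{i<n}(q^i-1)$. The first assertion is then Schur orthogonality. It implies the first pointwise bound, because $|J_\sigma|$ is constant on $\sN$-double cosets.

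For the second bound we may suppose that $g$ is monomial. Then $e'=\sigma(g)e$ is an eigenvector of $\sN'=g\sN g^{-1}$ for a non-degenerate character. The group $\sN'$ is the upper unipotent group for the ordering which reverses the blocks and keeps the order inside each block. Let $C=\{c_1<\dots<c_p\}$ be a largest block, so that $p=n-r$. Let $\sN_C$ be its upper unipotent group. For a set $D$ of indices outside $C$, let $X_i(D)$ be the product of the root groups $(d,c_i)$ with $d\in D$, and $Y_i(D)$ the product of the root groups $(c_i,d)$. Let $P_D$ be the projection onto the vectors fixed by $Y_1(D)\cdots Y_{p-1}(D)$.

Suppose that $x_0$ is an eigenvector of $\sN_C$ for a non-degenerate character and is fixed by $X_2(D),\dots,X_p(D)$. We claim that
\begin{equation}\label{exch}
\|P_Dx_0\|=q^{-|D|(p-1)/2}\|x_0\| .
\end{equation}
Let $x_i$ be the average of $x_{i-1}$ over $Y_i$. Assume inductively that $x_{i-1}$ is an $\sN_C$-eigenvector for the same character, fixed by $Y_1,\dots,Y_{i-1}$ and by $X_{i+1},\dots,X_p$. Let $y\in Y_i$. The group $\sN_C$ centralizes $y$ modulo $Y_1\cdots Y_{i-1}$, so $\sigma(y)x_{i-1}$ is again an $\sN_C$-eigenvector. For $j>i$, the commutator $[Y_i,X_j]$ lies in the root group $(c_i,c_j)$. Hence $\sigma(y)x_{i-1}$ is fixed by $X_j$ for $j\geq i+2$, and $X_{i+1}$ acts on it by a character which determines $y$. These vectors are therefore pairwise orthogonal, and $\|x_i\|=q^{-|D|/2}\|x_{i-1}\|$. This completes the induction and proves \eqref{exch}.

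Let $D$ be the set of indices before $C$ and $D'$ the set of indices after $C$. Then $P_{D'}e=e$ and $P_De'=e'$, and the two projections commute. So $(e',e)=(P_{D'}e',P_De)$. We apply \eqref{exch} to $(e',D')$ and to $(e,D)$, and use $|D|+|D'|=r$.
\end{proof}

\begin{proposition}\label{l3}
As $q\to\infty$, uniformly in $\sigma$, $\chi$ and $x\in\sigma$, we have
\[
\sum_{g\in\sG/\sZ\sN}|(x,\sigma(g)e)|^3\ll\|x\|^3,\qquad \sum_{g\in\sG/\sZ\sN,\ g\notin\sZ\sN}|J_\sigma(g)|^3=o(1).
\]
\end{proposition}

\begin{proof}
Put $Rx(g)=(x,\sigma(g)e)$. The function $Rx$ lies in a Gelfand--Graev space with central character, on which we use $\ell^p$ norms over $\sG/\sZ\sN$. The operator $RR^*$ has kernel $J_\sigma(g'^{-1}g)$. Write $RR^*=\sum_wC_w$ by restricting $J_\sigma$ to the cells. Then $C_1$ is the identity.

The Gelfand--Graev space is multiplicity free. Hence the eigenvalues of the normal operator $C_w$ are the sums of $J_\sigma\overline{J_{\sigma'}}$ over the cell of $w$, for generic $\sigma'$ with the same central character. Let $\beta$ be the maximum of all the $|J_{\sigma'}|$ on this cell. Then
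\[
\|C_w\|_{1\to\infty}\leq\beta,\qquad \|C_w\|_{2\to2}\ll\min\{q^{n-1},\ q^{\ell(w)+b-1}\beta^2\}.
\]
By interpolation, $\|C_w\|_{3/2\to3}\leq\|C_w\|_{1\to\infty}^{1/3}\|C_w\|_{2\to2}^{2/3}$.

If $\ell(w)>5(n-1)$, the first pointwise bound of Lemma \ref{bessel} gives $\|C_w\|_{3/2\to3}\ll q^{(5(n-1)-\ell(w))/6}$. Suppose that $0<\ell(w)\leq5(n-1)$. Since $n\geq32$, \eqref{length} forces $1\leq r\leq5$. The second pointwise bound and \eqref{length} give $\|C_w\|_{3/2\to3}\ll q^{r(7+3r-n)/6}$. Both exponents are negative. Thus $RR^*-1$ has norm $o(1)$ from $\ell^{3/2}$ to $\ell^3$. The first assertion follows by duality. For the second, apply $RR^*-1$ to a function supported on $\sZ\sN$.
\end{proof}

\section{Steinberg Vectors in Unramified Representations}

Let $\pi$ be the component of $\pi_j$ at a finite place $v$ where $\pi_j$ and $\psi$ are unramified and all the $c_{ji}$ are units. Write $q=q_v$, and let $K_1$ be the kernel of $K_v\to\sG$. The representation $\pi$ is an irreducible principal series. Hence $\pi^{K_1}$ is the permutation representation of $\sG$ on flags. Its only generic constituent is the Steinberg representation $\St$, which occurs once.

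Choose $a_v\in T(F_v)$ with $\alpha_i(a_v)=\varpi^{-1}$ for all $i$. Put $\Lambda(x)=W_x(a_v)$ for $x\in\pi$. Under $N(\mathcal O_v)$ this functional transforms by a non-degenerate character of $\sN$. It is non-zero on $\pi^{K_1}$, as one sees from the Jacquet integral of a section supported on $Bw_0N(\mathcal O_v)$, where $w_0$ is the long Weyl element. We normalize $x\mapsto W_x$ so that
\[
\Lambda(x)=(x,e)\quad\text{for } x\in\pi^{K_1},
\]
with $e\in\St$ a unit Whittaker vector. Let $\Lambda_\lambda$ be the restriction of $\Lambda\circ\pi(\varpi^\lambda)$ to $\St$. It vanishes unless $\lambda$ is dominant.

\begin{proposition}\label{stein}
For dominant $\lambda$ we have
\[
\delta(\varpi^\lambda)^{-1}\|\Lambda_\lambda\|^2\ll(1+\|\lambda\|)^{n^2}q^{(1+2\theta)\|\lambda\|}.
\]
\end{proposition}

This follows from the next two Lemmas. Let $MU$ be the standard parabolic subgroup whose Levi factor $M$ is the centralizer of $\lambda$. Let $\overline U$ be the opposite radical and $\ell=\dim U$. We write $P_\lambda(t;q)$ for the Hall--Littlewood polynomial. Note that its parameter is $q$ and not $q^{-1}$.

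\begin{lemma}
We have $\delta(\varpi^\lambda)^{-1}\|\Lambda_\lambda\|^2\ll q^{-\ell}|P_\lambda(t;q)|^2$.
\end{lemma}

\begin{proof}
For $x\in\St$, the vector $y=\pi(\varpi^\lambda)x$ is fixed by the lower triangular part of $K_1$. Its average over $K_1$ is thus its average over $N\cap K_1$, and so $\Lambda(y)=(y,e)$.

Let $\Omega$ be the compression of $\pi(\varpi^\lambda)$ to $\St$. It is $M(\mathbb F_q)$-equivariant, it factors through the projection onto $\St^U$, and its image lies in $\St^{\overline U}$. Both spaces are the Steinberg representation of $M(\mathbb F_q)$. Hence $\Omega$ is $c\geq0$ times a partial isometry between them, and $\|\Lambda_\lambda\|=c\|Pe\|$, where $P$ is the projection onto $\St^{\overline U}$.

By Schur's lemma, the sum of the projections attached to all conjugates of $M\overline U$ is the scalar $q^{-\ell}[\sG:M\overline U]\ll1$. The $q^\ell$ conjugates by $U(\mathbb F_q)$ are distinct, and the corresponding projections of $e$ all have the same norm. Therefore $\|Pe\|^2\ll q^{-\ell}$.

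It remains to bound $c$. Let $\eta\in\St$ be a unit Iwahori fixed vector. The partial isometry takes $\eta$ to a unit vector fixed by $(B\cap M)\overline U$, which is a multiple of a Weyl translate of $\eta$. So there is $w\in S_n\varpi^\lambda S_n$ with
\[
c=|(\pi(w)\eta,\eta)|=q^{-\ell(w)}|(T_w\eta,\eta)|,
\]
where $T_w$ is the standard basis element of the Iwahori--Hecke algebra. The $T_s$ for the simple reflections of $S_n$ act on $\eta$ by $-1$. Thus $|(T_w\eta,\eta)|$ is constant on the double coset. The minimal length in the double coset is $\ell(\varpi^\lambda)-\ell$, and $q^{-\ell(\varpi^\lambda)}=\delta(\varpi^\lambda)$. In terms of the Bernstein element $X^\lambda=\delta(\varpi^\lambda)^{1/2}T_{\varpi^\lambda}$ we obtain
\[
c\leq q^{\ell}\delta(\varpi^\lambda)^{1/2}|(X^\lambda\eta,\eta)| .
\]

Let $\epsilon_+$ and $\epsilon_-$ be the trivial and the sign idempotents of the finite Hecke algebra. Let $p(q)=[\sG:MU]$, regarded as a polynomial in $q$. Macdonald's formula \cite[Chapter V]{Mac}, in the generic Hecke algebra \cite{NR}, reads
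\[
\epsilon_+X^\lambda\epsilon_+=p(q^{-1})^{-1}P_\lambda(X;q^{-1})\,\epsilon_+ .
\]
The automorphism $q^{1/2}\mapsto-q^{-1/2}$ which fixes every $q^{-\ell(w)/2}T_w$ also fixes the Bernstein elements, and it exchanges $\epsilon_+$ and $\epsilon_-$. Hence $(X^\lambda\eta,\eta)=P_\lambda(t;q)/p(q)$. Since $p(q)\geq q^\ell$, we find $c\leq\delta(\varpi^\lambda)^{1/2}|P_\lambda(t;q)|$.
\end{proof}

\begin{lemma}
We have $|P_\lambda(t;q)|^2\leq(1+\|\lambda\|)^{n^2}q^{\ell+(1+2\theta)\|\lambda\|}$.
\end{lemma}

\begin{proof}
After a shift we may assume that all parts of $\lambda$ are positive. Write $m_j(\mu)$ for the multiplicity of $j$ in $\mu$. By \cite[III, $(5.11')$]{Mac}, $P_\lambda$ is a sum of monomials over Gelfand--Tsetlin patterns. The coefficient is a product over consecutive rows $\nu,\mu$, of lengths $k$ and $k-1$, of the factors $\prod_{j\in J^+}(1-q^{m_j(\mu)})$. Here $J^\pm$ is the set of $j$ with $m_j(\mu)=m_j(\nu)\pm1$, and all other multiplicities are unchanged. By \eqref{LRS}, it suffices to show that the total degree $E$ of the coefficient satisfies $2E\leq\ell+\|\lambda\|$.

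Put $Q(\mu)=\sum_j\binom{m_j(\mu)}2$ and $\Sigma^\pm=\sum_{j\in J^\pm}m_j(\mu)$. Then $Q(\nu)-Q(\mu)=\Sigma^--\Sigma^++|J^+|$ and $\Sigma^++\Sigma^-\leq k-1$. Hence
\[
2\Sigma^+\leq k-1-(Q(\nu)-Q(\mu))+|J^+| .
\]
We sum over $k$ and use $\binom n2-Q(\lambda)=\ell$. This gives $2E\leq\ell+\sum|J^+|$.

Let $c=\lambda_{\lceil n/2\rceil}$. If $j\in J^+$, there are indices with $\nu_i>\mu_i=j$ and $\mu_{i'}=j>\nu_{i'+1}$. We use $i$ if $j\geq c$ and $i'$ if $j<c$. By interlacing,
\begin{align*}
|J^+|&\leq\sum_i\big((\nu_i-c)^+-(\mu_i-c)^+\big)+\sum_i\big((c-\nu_{i+1})^+-(c-\mu_i)^+\big)\\
&\leq\sum_i|\nu_i-c|-\sum_i|\mu_i-c| .
\end{align*}
Summing over $k$ gives $\sum|J^+|\leq\|\lambda\|$.
\end{proof}

\section{Concentration in the Cusp}

\subsection{A vector valued cusp form}
Fix $j$ and a factorizable smooth vector $\varphi\in\pi_j$ with Whittaker function $W$. Let $v$ be a place as in Section 4 at which $\varphi$ is spherical, with $q=q_v$ large. Write $W=W^vW_v$ with $W_v(1)=1$. For $x\in\St$, let $g\mapsto\Phi(g)(x)$ be the form in $\pi_j$ with Whittaker function $W^vW_x$. Then $\Phi=\Phi_\varphi$ is a cusp form with values in the dual space $\St^*$. We denote its Whittaker function by $\mathbf W$. The norm $\|\Phi(g)\|$ is right $K_v$-invariant.

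Put $\Delta=\delta(a_v)=q^{n(n^2-1)/6}$ and $Y=Z(\A)B(F)\backslash G(\A)$. For $g\in Y$ let $m_i(g)=q/|\alpha_i(g)|$. The peak of $\Phi$ lies where all the $m_i(g)$ are comparable to $1$.

We use the following facts from reduction theory \cite[I.2]{MW}. For each $C$, the map from $\{g\in Y: |\alpha_i(g)|\geq C^{-1}\text{ for all }i\}$ to $Z(\A)G(F)\backslash G(\A)$ has bounded fibers. It is injective for small $C$ and surjective for large $C$. We fix a set $Y^+$ of this form on which it is surjective.

From now on $m=(m_i)$ denotes a tuple of positive numbers with $m_i\ll q$. Define
\[
Y(m)=\{g: m_i/2\leq m_i(g)\leq2m_i\text{ for all }i\},\qquad D(m)=\prod_im_i^{i(n-i)},
\]
\[
\mathcal M(m,\varphi)=\Delta\int_{Y(m)}\|\Phi_\varphi(g)\|^2\,dg .
\]
Every point of $Y(m)$ has a representative $ay$ of the following kind. The element $a$ is a positive real diagonal matrix, placed diagonally at the archimedean places, with $|\alpha_i(a)|=q/m_i$. The element $y$ lies in a compact set independent of $v$ and $m$. Below, $X$ runs over a finite subset of the enveloping algebra, which is also independent of $v$ and $m$.

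\begin{lemma}\label{sob}
We have $\sup_{Y(m)}\|\Phi\|^2\ll D(m)^{-1}\sum_X\sum_{m'}\mathcal M(m',X\varphi)$, where $m'$ runs over boundedly many tuples comparable to $m$.
\end{lemma}

\begin{proof}
Apply the Sobolev inequality for Hilbert space valued functions to $z\mapsto\Phi(gz)$, on a fixed neighborhood of $1$ in $Z(\A)\backslash G(\A)$. This is uniform in $v$, because $\|\Phi\|$ is $K_v$-invariant. A count of lattice points in $N(F)$ shows that the map $z\mapsto gz$ from this neighborhood to $Y$ has fibers of size $O(\delta(g))$. Finally $\delta(g)\asymp\Delta/D(m)$.
\end{proof}

For $1\leq b\leq c\leq n-1$, let $V_{b,c}$ be the abelian normal subgroup of $B$ formed by the root groups $(i,i')$ with $i\leq b$ and $i'>c$. We write $\Phi_V$ for the constant term along $V$.

\begin{lemma}\label{decay}
Let $V=V_{b,c}$ and $\rho=q^{-1}\prod_{i=b}^c(q/m_i)$. For every $A>0$,
\[
\Delta\int_{Y(m)}\|\Phi-\Phi_V\|^2\ll_A\max(1,\rho)^{-A}\sum_X\mathcal M(m,X\varphi).
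\]
\end{lemma}

\begin{proof}
A non-trivial character of $V(F)\backslash V(\A)$ is given by a non-zero matrix over $F$. Suppose that the corresponding Fourier coefficient is non-zero at $ay$. The level of $\Phi$ is fixed away from $v$ and is $K_1$ at $v$. Hence the entries of the matrix lie in $\mathfrak p_v^{-1}\mathfrak a$ for a fixed fractional ideal $\mathfrak a$. With $d=[F:\mathbb Q]$, some entry then has an archimedean conjugate of size $\gg q^{-1/d}$. The element $a$ dilates the corresponding root space by a factor $\gg(q\rho)^{1/d}$. So a bounded element of the Lie algebra acts on this Fourier coefficient at $ay$ by a scalar of size $\gg\rho^{1/d}$. We take powers of this element and apply Parseval's identity.
\end{proof}

\subsection{Fourier coefficients of rank one}
Let $Q$ be the standard parabolic subgroup of type $(k,n-k)$, with radical $U=V_{k,k}$. The characters of $U(F)\backslash U(\A)$ are indexed by matrices over $F$. Let $\Phi^{[k]}$ be the sum of the Fourier coefficients of $\Phi$ indexed by matrices of rank one. The usual mirabolic unfolding, which is the case $k=1$ or $n-1$, is too weak for our purpose when $m_1$ and $m_{n-1}$ are both large. We shall therefore unfold from the middle.

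\begin{proposition}\label{rankone}
Put $\kappa_i=2\min(i,k)(n-\max(i,k))/d_k$. Then
\[
\Delta\int_{Y(m)}\|\Phi^{[k]}\|^2\ll\prod_im_i^{\kappa_i}.
\]
\end{proposition}

\begin{proof}
We have $\kappa_i\geq2d_i$. The function $h=h_\kappa$ is a power of the modular character of $Q$, so it is left invariant under $Q(F)N(\A)$. We claim that
\begin{equation}\label{unfold}
\int_{Z(\A)Q(F)\backslash G(\A)}\|\Phi^{[k]}\|^2h=\int_{Z(\A)N(\A)\backslash G(\A)}\|\mathbf W\|^2h .
\end{equation}
The characters of rank one form a single orbit of $GL_k(F)\times GL_{n-k}(F)$, which contains $\psi_j|_U$. Modulo the center, the stabilizer is the product of two mirabolic subgroups. One fixes the last row in $GL_k$, and the other fixes the first column in $GL_{n-k}$. We apply Parseval's identity along $U$ and unfold. We then do the same along the columns $k,k-1,\dots,2$ of the first block, and along the rows $k+1,\dots,n-1$ of the second block. At each step the trivial character contributes nothing, by cuspidality. The non-trivial characters form one orbit, with the next mirabolic subgroup as stabilizer. This proves \eqref{unfold}.

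The right hand side of \eqref{unfold} is an Euler product. The part away from $v$ is bounded, by Lemma \ref{conv}. By Proposition \ref{stein} and $h(\varpi^\lambda)\leq q^{-2\|\lambda\|}$, the factor at $v$ is
\begin{equation}\label{atv}
\frac{h(a_v)}\Delta\sum_\lambda\frac{h(\varpi^\lambda)}{\delta(\varpi^\lambda)}\|\Lambda_\lambda\|^2=\frac{h(a_v)}\Delta\big(1+O(q^{2\theta-1})\big),
\end{equation}
where the term $1$ comes from $\lambda=0$. On $Y(m)$ we have $h\asymp h(a_v)\prod m_i^{-\kappa_i}$. The map from $Y(m)$ to $Z(\A)Q(F)\backslash G(\A)$ has bounded fibers, and the Proposition follows.
\end{proof}

For $k=1$ and $k=n-1$ we have $\Phi^{[k]}=\Phi$. The geometric mean of these two bounds is
\begin{equation}\label{mira}
\mathcal M(m,\varphi)\ll\prod_im_i^{\,n}.
\end{equation}

\subsection{The third moment}
For $M>1$ let $Y_M=\{g\in Y: M^{-1}\leq m_i(g)\leq M\text{ for all }i\}$.

\begin{theorem}\label{conc}
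As $M\to\infty$, the quantity $\Delta\int_{Y^+\setminus Y_M}\|\Phi\|^3$ tends to $0$, uniformly in $v$.
\end{theorem}

\begin{proof}
Put $m_i^+=\max(1,m_i)$, $D^+=D(m^+)$ and $m^-=\min(1,m_1,\dots,m_{n-1})$. We claim that there is $\varepsilon>0$ such that, for every $\varphi$,
\begin{equation}\label{claim}
\mathcal M(m,\varphi)\ll(D^+)^{1/3-\varepsilon}.
\end{equation}

Suppose first that $m_{k-1}^+m_k^+\leq q^{1/2}$ for some $k$ with $7\leq k\leq n-7$. Take $V=V_{k-1,k}$, so that $\rho\geq q^{1/2}$ in Lemma \ref{decay}. By that Lemma and \eqref{mira}, the contribution of $\Phi-\Phi_V$ is $O(1)$. The Fourier coefficients of $\Phi_V$ along $V_{k,k}$ involve only the row $k$, so they have rank one. Proposition \ref{rankone} applies, with $\kappa_i\leq\frac27i(n-i)$. Thus $\mathcal M(m,\varphi)\ll(D^+)^{2/7}$.

Otherwise $m_{k-1}^+m_k^+>q^{1/2}$ for the ten values $k=7,9,\dots,25$. The number $i(n-i)-3n$ is at least $3n-36$ for $6\leq i\leq n-6$. It is negative only when $d_i\leq3$, and its negative values add up to $-(6n+28)$. As $m_i^+\ll q$, we get
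\[
\prod_i(m_i^+)^{i(n-i)-3n}\gg q^{5(3n-36)-(6n+28)}\geq q^{80}.
\]
By \eqref{mira}, $\mathcal M(m,\varphi)^3\ll q^{-80}D^+$. Since $D^+\ll q^{n^3}$, this proves \eqref{claim}.

Now apply Lemma \ref{decay} with $V=V_{i,i}$, for which $\Phi_V=0$ and $\rho=m_i^{-1}$. It improves \eqref{claim} by a factor $(m^-)^A$, for any $A$. We also have $D(m)\geq(m^-)^{n^3}D^+$. Lemma \ref{sob} then gives
\[
\Delta\int_{Y(m)}\|\Phi\|^3\leq\mathcal M(m,\varphi)\sup_{Y(m)}\|\Phi\|\ll m^-(D^+)^{-\varepsilon}.
\]
The right hand side is independent of $v$ and is summable over $m\in(2^{\mathbb Z})^{n-1}$.
\end{proof}

\section{The Limit Formula}

Fix factorizable $\varphi_j\in\pi_j$ for $j=1,2,3$. Let $\Phi_j$, $\mathbf W_j$ and $e_j\in\St$ be the objects attached to $\varphi_j$ and $v$ above. Let $J_j$ be the Bessel function of $e_j$. For $l_j\in\St^*$ define
\[
\Theta(l_1,l_2,l_3)=\sum_{k\in\sG/\sZ\sN}l_1(ke_1)\,l_2(ke_2)\,l_3(ke_3).
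\]
The summand is well defined because $\psi_1\psi_2\psi_3=1$. Proposition \ref{l3} and H\"older's inequality give
\begin{equation}\label{theta}
|\Theta(l_1,l_2,l_3)|\ll\|l_1\|\,\|l_2\|\,\|l_3\| .
\end{equation}
We put
\[
\Xi_v=\sum_{k\in\sG/\sZ\sN}\Phi_1(\cdot)(ke_1)\otimes\Phi_2(\cdot)(ke_2)\otimes\Phi_3(\cdot)(ke_3).
\]
Then $\mathcal P(\Xi_v)$ is the integral of $\Theta(\Phi_1(g),\Phi_2(g),\Phi_3(g))$.

\begin{theorem}\label{limit}
We have $\displaystyle\lim_{q_v\to\infty}q_v^{\,n(n^2-1)/6}\,\mathcal P(\Xi_v)=I(W_1,W_2,W_3)$.
\end{theorem}

\begin{proof}
For fixed $M$ and large $q$, the set $Y_M$ injects into $Z(\A)G(F)\backslash G(\A)$. By \eqref{theta}, H\"older's inequality and Theorem \ref{conc}, the complement of its image contributes to $\Delta\mathcal P(\Xi_v)$ an amount which tends to $0$ as $M\to\infty$, uniformly in $v$.

Let $T_M$ be a relatively compact set of representatives, modulo $Z(\A)T(F)$, for the $y\in T(\A)$ with $M^{-1}\leq|\alpha_i(y)|\leq M$. It does not depend on $v$, and its $v$-components are units for large $q$. The set $Y_M$ is parametrized by $g=uya_vk$, with $u\in N(F)\backslash N(\A)$, $y\in T_M$ and $k\in K$. The measure is $\Delta^{-1}\delta(y)^{-1}du\,dy\,dk$. By Lemma \ref{conv}, it suffices to prove that for fixed $M$
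\begin{equation}\label{goal}
\Delta\int_{Y_M}\Theta(\Phi_1,\Phi_2,\Phi_3)\longrightarrow\sum_{\gamma\in T(F)/Z(F)}\int_{T_M}\int_K\prod_jW_j(\gamma yk)\,\frac{dk\,dy}{\delta(y)} .
\end{equation}

The normal subgroups $V_{i-1,i}$ generate $N'=[N,N]$. By Lemma \ref{decay} and \eqref{mira}, we have $\Delta\int_{Y_M}\|\Phi_j-(\Phi_j)_{N'}\|^2=o(1)$. By cuspidality,
\[
(\Phi_j)_{N'}(g)=\sum_{\gamma\in T(F)/Z(F)}\mathbf W_j(\gamma g),
\]
and the terms are orthogonal in $u$. For a finite set $\Gamma$ of $\gamma$, let $\Phi_j^\Gamma$ be the partial sum.

We estimate the omitted terms by comparison with the right hand side of \eqref{unfold}. This is possible because $h(\gamma g)=h(g)\asymp_Mh(a_v)$ on $Y_M$. Consider the $\gamma$ for which some $\alpha_i(\gamma)$ is not a unit at $v$. They correspond to $\lambda\neq0$ in \eqref{atv}, so they contribute $o(1)$. For the other $\gamma$ we have $\|\mathbf W_j(\gamma g)\|=|W_j(\gamma yk)|$. They contribute a tail of the convergent integral in Lemma \ref{conv}. Hence
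\[
\limsup_{q\to\infty}\ \Delta\int_{Y_M}\|\Phi_j-\Phi_j^\Gamma\|^2
\]
tends to $0$ as $\Gamma$ increases. On $Y_M$ we have $\|\Phi_j\|\ll_M1$ by Lemma \ref{sob}, and $\|\Phi_j^\Gamma\|\ll_{M,\Gamma}1$. So we may replace $\Phi_1,\Phi_2,\Phi_3$ in \eqref{goal}, one after the other, by large partial sums $\Phi_j^{\Gamma_j}$, with an arbitrarily small error.

Fix $\gamma_j\in\Gamma_j$. For large $q$ these are units at $v$, and
\[
\mathbf W_j(\gamma_jg)(x)=\psi_j(\gamma_ju\gamma_j^{-1})\,W_j(\gamma_jyk)\,(\gamma_jy_vk_vx,e_j).
\]
The value of $\Theta$ on the last factors is $\sum_{z\in\sG/\sZ\sN}\prod_jJ_j(\gamma_jz)$. By the second part of Proposition \ref{l3}, this is $1+o(1)$ if the three $\gamma_j$ have the same image in $\sG/\sZ$, and $o(1)$ otherwise. For large $q$ the first case means that $\gamma_1=\gamma_2=\gamma_3$ in $T(F)/Z(F)$. The three characters of $u$ then cancel, and we obtain \eqref{goal}.
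\end{proof}

\section{Non-vanishing of the Local Integrals}

In the first two subsections $F$ is a local field of characteristic zero. Let $\fg$, $\fb$ and $\fn$ be the Lie algebras of $G$, $B$ and $N$. Let $\fg_d$ be the span of the $E_{i,i+d}$. We write $\fb_0$ and $\overline\fb_0$ for the upper and the lower triangular matrices of trace zero; these spaces are dual to each other. For $u\in N$ put $f_j^u=uf_ju^{-1}\in f_j+\fb$, and define
\[
\mu:N^3\to\fb_0,\qquad\mu(u_1,u_2,u_3)=f_1^{u_1}+f_2^{u_2}+f_3^{u_3}.
\]
The annihilator of the image of $d\mu$ is
\begin{equation}\label{coker}
\{Y\in\overline\fb_0:[Y,f_j^{u_j}]\in\fb\text{ for }j=1,2,3\}.
\end{equation}

\subsection{A triple of nilpotent matrices}

\begin{lemma}\label{triple}
There is $(u_1,u_2,u_3)\in N^3$, arbitrarily close to $1$, with the following properties.
\begin{enumerate}
\item[$(\mathrm i)$] The map $\mu$ vanishes and is submersive at this point.
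\item[$(\mathrm{ii})$] If $g\in G$ and $s\in F^{n-1}$ satisfy $gf_j^{u_j}g^{-1}\in\sum_is_ic_{ji}E_{i+1,i}+\fb$ for $j=1,2$, then $g\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the identity, an element of \eqref{coker} commutes with $f_1$ and $f_2$. It is a polynomial in $f_1$ without constant term. The $c_{2i}$ are distinct, so $f_1^k$ does not commute with $f_2$ for $1\leq k\leq n-2$. Thus \eqref{coker} is the line through $E_{n1}$.

The entries of $\mu$ other than $\mu_{1n}$ therefore cut out a manifold near $1$, with tangent space $\mathfrak k=\{(X_j)\in\fn^3:\sum_j[X_j,f_j]=0\}$. On this manifold $\mu_{1n}$ has a critical point at $1$, with Hessian
\[
H(X,X')=\sum_j\langle[X'_j,[X_j,f_j]],E_{n1}\rangle=-\sum_j\langle[X_j,f_j],[X_j',E_{n1}]\rangle .
\]
The space $\mathfrak k\cap\fg_{n-2}^3$ has dimension at least $3$, while $\dim\fg_{n-2}=2$. So it contains an $X'$ whose three components are not all equal. The elements $Y_j=[X_j',E_{n1}]$ lie in the span of $E_{21}$ and $E_{n,n-1}$, and they are not all equal.

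Suppose that $H(X,X')=0$ for all $X\in\mathfrak k\cap\fg_2^3$. By duality there is $Y\in\fg_{-1}$ with $[f_j,Y_j-Y]=0$ for all $j$. Then $Y_j-Y=z_jf_j$ for scalars $z_j$. The entries $(3,2)$ and $(4,3)$ show that all $z_j$ vanish, which is a contradiction. Hence some $X\in\mathfrak k\cap\fg_2^3$ has $H(X,X')\neq0$. For reasons of degree, $H(X,X)=0$. So $X$ is a simple zero of the Hessian form. By the implicit function theorem there are points arbitrarily close to $1$ which satisfy (i).

The points satisfying (i) near one such point are Zariski dense in a component of $\mu^{-1}(0)$ of dimension $2\dim N-(n-1)$. This component projects injectively to $(u_1,u_2)$, because the centralizer of $f_3$ in $N$ is trivial. Its image has codimension $n-1$ in $N^2$. It therefore suffices to show that, over $\overline F$, the pairs violating (ii) form a set of codimension greater than $n-1$.

Let $\mathcal X_j=\{Bg:gf_jg^{-1}\in\fg_{-1}+\fb\}$ be the Peterson variety of $f_j$. By Peterson's theorem \cite[Section 4]{Ri}, it meets the cell $B\backslash BwN$ only if $w$ is block anti-diagonal as in Section 3, and the intersection then has dimension $b-1$. If $g\in BwN$ violates (ii), then $w\neq1$ and $Bgu_j\in\mathcal X_j$ for $j=1,2$. The group $N$ acts transitively on the cell. So the pairs for which such a $g$ exists have codimension at least $\ell(w)-2(b-1)$. By \eqref{length}, this exceeds $n-1$ when $r\geq2$.

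If $r=1$, then $w$ is an $n$-cycle. There is an $i$ with $w(i+1)=w(i)+1$ and $w(i)\neq i$. The $(w(i)+1,w(i))$ entries of $gf_1^{u_1}g^{-1}$ and $gf_2^{u_2}g^{-1}$ are non-zero and in the ratio $1:i$. The hypothesis of (ii) requires the ratio $1:w(i)$. So this case does not occur.
\end{proof}

\subsection{The local trilinear form}

\begin{theorem}\label{local}
Let $\pi_1,\pi_2,\pi_3$ be irreducible generic unitary representations of $GL_n(F)$ with central characters of product one. There are $W_j\in\mathcal W(\pi_j,\psi_j)$ such that $\int_{ZN\backslash G}W_1W_2W_3\,dg\neq0$.
\end{theorem}

\begin{proof}
The integral converges by \eqref{gauge}. Let $\tau\in F$ be large, and choose $a_\tau\in T$ with $\alpha_i(a_\tau)=\tau$ for all $i$. Put $\Lambda_j(x)=W_x(a_\tau)$. This functional transforms under $N$ by $\psi(\tau\langle f_j,u\rangle)$. We shall find $x_j\in\pi_j$ such that
\[
\mathcal F(g)=\prod_j\Lambda_j(\pi_j(g)x_j)
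\]
has a non-zero integral over $ZN\backslash G$.

Take $(u_j)$ as in Lemma \ref{triple}, with $u_j\in K$ if $F$ is non-archimedean. Let $\zeta_j\geq0$ be smooth functions on $N$, positive at $u_j$ and with small support $\mathcal U_j$. Let $\mathcal N$ be a small neighborhood of $0$ in $\overline\fb_0$. We can arrange the following two properties.
\begin{enumerate}
\item[(a)] For each $Y\in\overline\fb_0$ there is $j$ such that $[Y,f_j^u]$ has norm $\gg\|Y\|$ modulo $\fb$ for all $u\in\mathcal U_j$. Equivalently, $u\mapsto\langle f_j^u,Y\rangle$ has gradient $\gg\|Y\|$ on $\mathcal U_j$.
\item[(b)] If $a\in T$, $k\in K$ and $ak\notin ZN(1+\mathcal N)$, there is $j$ such that $kf_j^uk^{-1}-a^{-1}f_ja$ has an entry below the diagonal which is $\gg1$ for all $u\in\mathcal U_j$. If $F=\mathbb C$, this holds for its real part or for its imaginary part.
\end{enumerate}
Property (a) is the vanishing of \eqref{coker}. It is enough to check (b) for $u=u_j$ and then to shrink $\mathcal U_j$. If (b) fails along a sequence $(a,k)$, then the $\alpha_i(a)$ are bounded. We pass to a subsequence on which $k$ and the $\alpha_i(a)$ converge. By Lemma \ref{triple} (ii), the limit of $k$ lies in $B$. Comparing the subdiagonal entries, we see that $ak$ tends to the identity in $ZN\backslash G$. This is a contradiction.

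We shall show that, for a fixed $c>0$ and suitable $x_j$ depending on $\tau$,
\begin{equation}\label{loclim}
|\tau|^{\dim\fb_0}\int_{ZN\backslash G}\mathcal F\longrightarrow c\int_{\overline\fb_0}\int_{N^3}\prod_j\zeta_j(u_j')\,\psi(\langle\mu(u'),Y\rangle)\,du'\,dY .
\end{equation}
Since $\mu$ is submersive on the support, the push forward of $\prod_j\zeta_j$ under $\mu$ is a smooth function with compact support, and it is positive at $0$. By Fourier inversion the right hand side of \eqref{loclim} is positive. So \eqref{loclim} proves the Theorem.

\vskip.05in
\noindent\emph{The non-archimedean case.}
Take $\tau=\varpi^{-2l}$ with $l$ large. The theory of Howe vectors (\cite{Ro}, see also \cite{Ch}), conjugated by a diagonal matrix, gives a constant $C$ and vectors $h_j\in\pi_j$ with
\[
\Lambda_j(h_j)=1,\qquad\pi_j(1+X)h_j=\psi(\tau\langle f_j,X\rangle)h_j\quad\text{for }X\equiv0\bmod\varpi^{l+C}.
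\]
The vector $\pi_j(u)h_j$ has the same equivariance, with $f_j^u$ in place of $f_j$. Put
\[
x_j=\int_N\zeta_j(u)\,\psi(-\tau\langle f_j,u\rangle)\,\pi_j(u)h_j\,du .
\]
Suppose that $\Lambda_j(\pi_j(aku)h_j)\neq0$. Comparing the two characters of the principal congruence subgroup of $N$ of level $l+C$, we find that
\[
kf_j^uk^{-1}-a^{-1}f_ja\in\fb+O(q^{-l}).
\]
By (b), $\mathcal F$ is supported in $ZN(1+\mathcal N)$. Taking $a=1$ and $k=1+Y$, we see from (a) that $\mathcal F(1+Y)=0$ unless $\|Y\|\ll q^{-l}$. For such $Y$,
\[
\Lambda_j(\pi_j(1+Y)x_j)=\int_N\zeta_j(u)\,\Lambda_j(\pi_j(1+u^{-1}Yu)h_j)\,du .
\]
On each ball of a fixed small radius in $u$, the equivariance of $h_j$ shows that the integrand is a constant times $\psi(\tau\langle f_j^u,Y\rangle)$. By (a), one of the three integrals vanishes unless $\|\tau Y\|\ll1$. In that range $Y\equiv0\bmod\varpi^{l+C}$, and the integrand is exactly $\zeta_j(u)\psi(\tau\langle f_j^u,Y\rangle)$. This gives \eqref{loclim}.

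\vskip.05in
\noindent\emph{The archimedean case.}
Take $\tau>0$. By Casselman's theorem, $\pi_j$ is a quotient of a principal series. The pull back of its Whittaker functional is a non-zero multiple of the Jacquet integral \cite[Section 15.4]{Wa}. After rescaling $\Lambda_j$ by a constant times a fixed complex power of $\tau$, we have
\[
\Lambda_j(x)=\int_Nx(w_0u)\,\psi(-\tau\langle f_j,u\rangle)\,du
\]
for sections $x$ with compact support in the open cell. Let $x_j$ be the section with
\[
x_j(w_0u)=\psi(\tau\langle f_j,u\rangle)\,\zeta_j(u^{-1}).
\]
We call $\zeta_j$ its amplitude. An element $X\in\fg$ acts on amplitudes as multiplication by $d\psi(\tau\langle f_j^u,X\rangle)$, plus a first order operator independent of $\tau$.

For $Y\in\mathcal N$, the number $\Lambda_j(\pi_j(1+Y)x_j)$ is an oscillatory integral over $N$. Its phase is $\tau(\langle f_j^u,Y\rangle+O(\|Y\|^2))$ and its amplitude is $\zeta_j(u)+O(\|Y\|)$. The errors are smooth, and their derivatives in $u$ satisfy the same bounds. By (a) and integration by parts, $\mathcal F(1+Y)\ll_A(1+\|\tau Y\|)^{-A}$. By dominated convergence, the contribution of $ZN(1+\mathcal N)$ has the limit stated in \eqref{loclim}.

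Now let $ak\notin ZN(1+\mathcal N)$. By (b) there are $j$ and a unit vector $X\in\fn$ such that $d\psi(\langle kf_j^uk^{-1}-a^{-1}f_ja,X\rangle)$ has absolute value $\gg1$ on $\mathcal U_j$. The functional $\Lambda_j\circ\pi_j(ak)$ vanishes on the image of
\[
L=\pi_j(k^{-1}Xk)-d\psi(\tau\langle a^{-1}f_ja,X\rangle).
\]
On amplitudes, $L$ is multiplication by a function of size $\gg\tau$ with derivatives $O(\tau)$, plus a first order operator with bounded coefficients. We divide by this function repeatedly. Modulo the image of $L$, this replaces $x_j$ by a section whose amplitude, with any given number of its derivatives, is $O(\tau^{-A})$. The bound is uniform in $a$ and $k$. Every seminorm of the other two sections grows at most polynomially in $\tau$. By \eqref{gauge}, the complement of $ZN(1+\mathcal N)$ contributes $O(\tau^{-A})$ for every $A$. This proves \eqref{loclim}.
\end{proof}

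\subsection{Proof of the main Theorem}
We return to a number field $F$. Choose a finite set $S$ of places such that all the data are unramified outside $S$ and the unramified factors of $I$ outside $S$ are non-zero. By Section 2, their product converges to a non-zero number. At the places in $S$ we choose Whittaker functions as in Theorem \ref{local}. Then $I(W_1,W_2,W_3)\neq0$. By Theorem \ref{limit}, $\mathcal P(\Xi_v)\neq0$ for all but finitely many $v$. This proves (i).

Let $\mathcal V$ be the closed span of the products $\varphi_1\varphi_2$. It is a $G(\A)$-invariant subspace of the $L^2$-space with central character $\omega_1\omega_2$. Let $\sigma$ be an irreducible cuspidal subspace of that $L^2$-space. Part (i), with $\pi_3=\overline\sigma$, shows that the orthogonal projection from $\sigma$ to $\mathcal V$ is non-zero. Hence $\mathcal V$ contains a subrepresentation isomorphic to $\sigma$. The discrete spectrum of $GL_n$ has multiplicity one \cite{MW2,Sh}, so $\sigma\subset\mathcal V$. This proves (ii). \qed

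\begin{thebibliography}{99}

\bibitem{BT} F. Brumley and N. Templier, \emph{Large values of cusp forms on $GL_n$}, Selecta Math. \textbf{26} (2020).

\bibitem{Ch} J. Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{CPS} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Derivatives and $L$-functions for $GL_n$}, in Representation theory, number theory, and invariant theory, Progr. Math. \textbf{323}, 2017.

\bibitem{Ge} S. I. Gelfand, \emph{Representations of the full linear group over a finite field}, Mat. Sb. \textbf{83} (1970).

\bibitem{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem{HK} M. Harris and S. Kudla, \emph{On a conjecture of Jacquet}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

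\bibitem{Ic} A. Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. \textbf{145} (2008).

\bibitem{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem{JLST} D. Jiang, D. Liu, B. Sun and F. Tian, \emph{Local Jacquet--Shalika integrals and modifying factors}, arXiv:2609.05220.

\bibitem{Jo} Y. Jo, \emph{Derivatives and exceptional poles of the local exterior square $L$-function for $GL_m$}, Math. Z. \textbf{294} (2020).

\bibitem{JY} Y. Jo and A. Yadav, \emph{Finite-sum realization of archimedean Asai and exterior-square $L$-factors}, arXiv:2608.12722.

\bibitem{LM} E. Lapid and Z. Mao, \emph{On the asymptotics of Whittaker functions}, Represent. Theory \textbf{13} (2009).

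\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. \textbf{66}, Part 2, 1999.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.

\bibitem{MW2} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{NR} K. Nelsen and A. Ram, \emph{Kostka--Foulkes polynomials and Macdonald spherical functions}, in Surveys in combinatorics 2003, London Math. Soc. Lecture Note Ser. \textbf{307}.

\bibitem{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem{Pr} D. Prasad, \emph{Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors}, Compositio Math. \textbf{75} (1990).

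\bibitem{Ra} R. Raghunathan, \emph{On the exterior square $\varepsilon$-factors of $GL_n$}, arXiv:2607.04908.

\bibitem{Ri} K. Rietsch, \emph{Totally positive Toeplitz matrices and quantum cohomology of partial flag varieties}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Ro} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. \textbf{466}, 1975.

\bibitem{Sh} J. Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. \textbf{100} (1974).

\bibitem{To} P. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975).

\bibitem{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\end{thebibliography}

\end{document}
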